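\documentclass[fleqn,a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\T}{{\cal T}}
\newcommand{\N}{{\cal N}}
\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\begin{document}
\allowdisplaybreaks

\begin{center}
{\Large\bf Open sets of non-rigid geodesic flows\\[2mm]
on surfaces of arbitrary genus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Every closed surface, in particular every surface of negative Euler
characteristic, is shown to carry a non-empty open set of Riemannian metrics
none of which is determined by its geodesic flow. Namely, a metric containing
a nearly round cap larger than a hemisphere belongs to an infinite dimensional
family of metrics with smoothly conjugate geodesic flows. No symmetry is
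required, and the rest of the surface is arbitrary. Thus generic conjugacy
rigidity, generic length spectrum rigidity and generic lens rigidity all fail
in every genus.

The proof converts any small reversible Finsler perturbation supported in the
cap into a Riemannian one without disturbing the motion outside the cap.
\end{abstract}

\section{Introduction}

A Riemannian metric can be observed through its geodesics in several ways, and
each of them leads to its own notion of rigidity.

A metric on a closed surface is called conjugacy rigid if it is isometric to
every metric whose geodesic flow is conjugate to its own by a time preserving
diffeomorphism. It is length spectrum rigid if it is already determined by the
lengths and free homotopy classes of all its closed geodesics. A metric on a
surface with boundary is lens rigid if it is determined, up to isometries
fixing the boundary, by the exit vectors and travel times of the geodesics
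issued from the boundary.

These properties are well understood in the absence of conjugate points.
Deformation rigidity of negatively curved surfaces was proved in \cite{GK},
and global rigidity in \cite{Otal} and \cite{Croke}. Marked length spectrum
rigidity was extended to Anosov surfaces in \cite{GLP}. For surfaces with
boundary see \cite{Mukh}, \cite{PU}, \cite{Guillarmou}, and for a survey see
\cite{survey}.

Non-rigid metrics are also known. The flows of Zoll spheres are conjugate to
the round one \cite{Wein}, and such spheres form an infinite dimensional family
\cite{Guillemin}. Moreover, every manifold carries families of non-isometric
metrics with conjugate flows \cite{CK}. These examples rely on exact
periodicity or on pieces with continuous symmetries, and an arbitrarily small
perturbation destroys both. So they leave open whether a {\it generic} metric
is rigid. The question is most natural for surfaces of negative Euler
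characteristic, where open sets of rigid metrics are known to exist.

We answer it in the negative for all closed surfaces. Suppose that a surface
contains a disc on which the metric is close to that of a spherical cap larger
than a hemisphere. We prove that {\it any small conformal change of the metric
near the rim of the cap can be compensated by a conformal change deeper inside,
so that the geodesic flow stays the same up to a smooth conjugacy}. The
conjugacy is the identity outside the cap. The hypothesis is open, and any
metric can be made to satisfy it by a conformal change in a prescribed disc.
The precise statements are Theorems \ref{T1}--\ref{T3} of section 5.

The problem is reduced to a linear transport equation by the Nash--Moser
theorem, as was done for Zoll metrics in \cite{Guillemin}. The new point is to
solve this equation with prescribed supports for a flow which is neither
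periodic nor integrable. This is done in section 4 with the help of conjugate
points. The relation to earlier work is described more fully in section 6, and
the estimates are collected in the Appendix.

\section{Geodesic flows on a large spherical cap}

All surfaces are connected, and all metrics and functions are smooth unless a
Sobolev space is named. Let $Y$ be the bundle of oriented tangent directions of
a surface. Functions on the surface are treated as functions on $Y$. A metric
$g$ defines the contact form
\[
\alpha_g=\frac{g(\xi,dx)}{|\xi|_g},\qquad \alpha_{e^{2u}g}=e^u\alpha_g .
\]
Its Reeb field $X_g$ generates the unit speed geodesic flow $\varphi_t$. Hence
a diffeomorphism $\Phi$ with $\Phi^*\alpha_{g'}=\alpha_g$ conjugates the flows
of $g$ and $g'$ and preserves time.

Let $\sigma$ be the reversal of directions. Functions and forms are called even
or odd according to their behaviour under $\sigma^*$. The form $\alpha_g$ is
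odd, and $X_g$ interchanges even and odd functions.

Until section 5 the surface is $S^2$. We denote by $R_s$ the rotation of
directions through the $g$-angle $s$, so that $R_\pi=\sigma$. Let $g_0$ be the
unit round metric, $r$ the $g_0$-distance from the north pole, and $z=\cos r$.
We write $D_a$ for the closed cap $r\leq a$ and $Y_a$ for the part of $Y$ over
it. Three radii are fixed throughout:
\[
\frac\pi2<a_0<a<b<\pi .
\]

We use tame Fr\'echet spaces and smooth tame maps in the sense of \cite{Ham}.
Sections of a vector bundle supported in a compact domain with smooth boundary
form a tame space (\cite{Ham}, II.1.3). So do its even and odd parts, which are
tame direct summands. Two results of \cite{Ham} will be applied.

\begin{itemize}
\item[(H1)] If a smooth tame family of invertible linear maps has a tame family
of inverses, then the latter is smooth tame (Theorem II.3.1.1).
\item[(H2)] Let $P$ be a smooth tame map between tame spaces, defined near $0$,
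with $P(0)=0$. If $DP$ has a smooth tame family of right inverses, then $P$ has
near $0$ a smooth tame right inverse sending $0$ to $0$ (Theorem III.1.1.3).
\end{itemize}

The metric $g$ will range over an open neighbourhood $\N$ of $g_0$ in the
$C^\infty$ topology, which will be shrunk finitely many times. Let $|\cdot|_n$
be the $C^n$ norm and $\|\cdot\|_n$ the norm of the Sobolev space $H^n$. A
family of linear operators $T_g$ belongs to the class $\T(l,m)$ if
$(g,h)\mapsto T_gh$ is smooth tame and, for some $k$ such that $|g|_k$ is
bounded on $\N$,
\begin{equation}\label{class}
\|T_gh\|_{m+n}\leq C_n\left(\|h\|_{l+n}+|g|_{n+k}\|h\|_l\right),
\qquad n=0,1,2,\dots
\end{equation}
An operator of class $\T(l,m)$ followed by one of class $\T(m,m')$ is of class
$\T(l,m')$. Multiplications, changes of variables and integrations along the
flow belong to $\T(l,l)$ for every $l\geq0$, see Appendix A.1.

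\section{Determining equations}

Fix $g\in\N$. Let ${\cal B}$ be the space of odd 1-forms on $Y$ supported in
$Y_b$, and let ${\cal V}$ be the space of functions supported in the annulus
$a\leq r\leq b$. Given small $\beta\in{\cal B}$ and $v\in{\cal V}$, we want to
solve the equation
\begin{equation}\label{main}
\Phi^*\left(e^{u+v}\alpha_g\right)=\alpha_g+\beta .
\end{equation}
The unknowns are a function $u$ supported in $D_a$ and a diffeomorphism $\Phi$
of $Y$ which commutes with $\sigma$ and is the identity outside $Y_b$.

Choose a $\sigma$-invariant Riemannian metric on $Y$ and put
$\Phi(\xi)=\exp_\xi Z(\xi)$, where $Z$ is a small $\sigma$-invariant vector
field supported in $Y_b$. Then (\ref{main}) reads $P(Z,u,v)=(\beta,v)$, where
\begin{equation}\label{P}
P(Z,u,v)=\left(\Phi^*(e^{u+v}\alpha_g)-\alpha_g,\ v\right)
\in{\cal B}\times{\cal V}.
\end{equation}
This map is smooth tame, since composition and inversion of diffeomorphisms are
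smooth tame operations (\cite{Ham}, II.2.3).

Let us linearize $P$ at an arbitrary small $(Z,u,v)$. Denote
$g'=e^{2(u+v)}g$, $\alpha=\alpha_{g'}$ and $W=\dot\Phi\circ\Phi^{-1}$. The
correspondence $\dot Z\mapsto W$ is an isomorphism of the space of
$\sigma$-invariant fields supported in $Y_b$, smooth tame in both directions.
To find a right inverse of $DP$ we have to solve
\begin{equation}\label{lin}
{\cal L}_W\alpha+\dot u\,\alpha=\gamma,\qquad
\gamma=\Phi_*\dot\beta-\dot v\,\alpha\in{\cal B}.
\end{equation}
Set $W=FX_{g'}+W'$ with $\alpha(W')=0$. Then (\ref{lin}) is equivalent to the
system
\begin{gather}
X_{g'}F+\dot u=\gamma(X_{g'}),\label{det1}\\
i_{W'}d\alpha=\gamma-dF-\dot u\,\alpha .\label{det2}
\end{gather}
If (\ref{det1}) holds, the right hand side of (\ref{det2}) annihilates
$X_{g'}$, and (\ref{det2}) defines $W'$ algebraically. If in addition $F$ is
odd and supported in $Y_b$, then $W$ is $\sigma$-invariant and supported in
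$Y_b$. The function $\gamma(X_{g'})$ is even. So only the scalar equation
(\ref{det1}) is essential, and what we need is the following statement.

\begin{proposition}\label{prop}
The neighbourhood $\N$ can be chosen so that for every $g\in\N$ and every even
function $w$ supported in $Y_b$ the equation
\begin{equation}\label{transport}
X_gF+f=w
\end{equation}
has a solution in which $F$ is odd and supported in $Y_b$, while $f$ is a
function on $S^2$ supported in $D_a$. This solution is linear in $w$, and the
map $(g,w)\mapsto(F,f)$ is smooth tame.
\end{proposition}

\section{Solution of the transport equation}

We write $w\equiv w'$ if the even part of $w-w'$ equals $X_gF$ for an odd
function $F$ supported in $Y_b$. Clearly $\sigma^*w\equiv w$. Also
$X_gF\equiv0$ for any $F$ supported in $Y_b$, as is seen by taking the odd part
of $F$. Equation (\ref{transport}) means that $f\equiv w$.

Each equivalence used below comes with an explicit formula for $F$, which is
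smooth tame in $g$ and in the data. Therefore it is sufficient to keep track of
$f$.

\subsection{Reduction of the support}

\begin{lemma}\label{L1}
Every function $w$ supported in $Y_b$ is equivalent to a function supported in
$Y_a$.
\end{lemma}

\begin{proof}
We have $X_{g_0}^2z=-z$. Hence, for $g$ close to $g_0$, the function $X_g^2z$
has a positive lower bound over the region $r\geq a_0$. Starting from a
direction $\xi$ over this region, follow the geodesic forwards or backwards so
that $z$ decreases. After a bounded time $\tau(\xi)$ we reach its lowest point,
where $X_gz=0$. The function $\tau$ is smooth by the implicit function theorem,
and $X_g\tau=-1$.

Let $\vartheta$ be a function on $S^2$ which vanishes near $D_{a_0}$ and equals
1 near the set $r\geq a$. Put
\[
F(\xi)=-\vartheta\int_0^{\tau(\xi)}w(\varphi_t\xi)\,dt .
\]
Then $X_gF=w$ for $r\geq a$. If $\xi$ lies over the set $r\geq b$, so does the
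whole path of integration, and $F(\xi)=0$. Thus $w\equiv w-X_gF$, and the last
function is supported in $Y_a$.
\end{proof}

\subsection{The round metric}

\begin{lemma}\label{L2}
If $w$ is even and supported in $Y_a$, then $w=X_{g_0}F+f$, where $F$ is odd
and supported in $Y_a$, and $f$ is supported in $D_a$.
\end{lemma}

\begin{proof}
The integrals of $w$ over oriented great circles do not depend on the
orientation. The Funk transform is a bijection of the space of smooth
antipodally symmetric functions on $S^2$ \cite{Funk}, \cite{Guillemin}. So
there is such a function $f_0$ with the same integrals as $w$.

Since $a>\pi/2$, there is a function $\vartheta$ supported in $D_a$ with
$\vartheta(x)+\vartheta(-x)=2$. The function $f=\vartheta f_0$ has the same
integrals over great circles as $f_0$. Consequently
\[
F_0=\frac1{2\pi}\int_0^{2\pi}t\,(w-f)\circ\varphi_t\,dt
\]
satisfies $X_{g_0}F_0=w-f$.

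It remains to correct the support. Let $-\lambda(\xi)$ be the minimum of $z$ on
the great circle through $\xi$. Where $\lambda>0$, let $\xi_*$ be the direction
of this circle at its lowest point. Both $\lambda$ and $\xi_*$ are smooth there
and constant along the flow. Take a cutoff $\vartheta_1(\lambda)$ which
vanishes near $0$ and equals 1 for $\lambda\geq|\cos a|$. Then
$G(\xi)=\vartheta_1(\lambda)F_0(\xi_*)$ is smooth and $X_{g_0}G=0$. If $\xi$
lies over the set $r\geq a$, then $w-f$ vanishes on the descending arc from
$\xi$ to $\xi_*$, so $F_0(\xi)=G(\xi)$. The odd part of $F_0-G$ is the required
function.
\end{proof}

\subsection{Tubes with conjugate points}

The preceding proof uses periodicity and does not apply to other metrics. For
them we first solve (\ref{transport}) in thin flow tubes, up to a more regular
remainder.

Fix $\xi\in Y_a$ and $0<\delta<a_0-\pi/2$. Parametrize the great circle through
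$\xi$ so that $z=\lambda\cos t$ with $0\leq\lambda\leq1$, and let
$t_\xi\in[-\pi,\pi]$ correspond to $\xi$. Put
\[
J=\left[-\frac\pi2-\delta,\ \frac\pi2+\delta\right].
\]
The arc $t\in J$ is longer than $\pi$ and lies in $\Int D_{a_0}$. The smallest
interval containing $J$ and $t_\xi$ is shorter than $2\pi$, and its arc lies in
$D_a$. Hence it is contained in the interior of a compact interval $I$, shorter
than $2\pi$, whose arc lies in $\Int D_b$. We also fix a function
$\chi(t)\geq0$ with integral 1, supported in $\Int J$ and positive for
$|t|\leq(\pi+\delta)/2$.

Take a small disc in $Y$ centred at the point $t=0$ of the orbit and tangent
there to $\ker\alpha_{g_0}$. Its tangent vectors at the centre are initial data
of normal Jacobi fields $j$. Choose coordinates $y\in\R^2$ on the disc, with
$y=0$ and $dy=(j'(0),-j(0))$ at the centre. The tube is parametrized by
$\Psi_g(y,t)=\varphi_t(y)$. In these coordinates small rotations have the form
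\begin{equation}\label{rot}
R_s\Psi_g(y,t)=\Psi_g(y+sq,\,t'),
\end{equation}
where $q$ and $t'$ are smooth functions of $(y,t,s)$.

The generator of $R_s$ at the point $t$ of the central round orbit corresponds
to the Jacobi field $j=\sin(\,\cdot-t)$. Therefore
\[
q(0,t,0)=e_t\quad\text{for } g=g_0,\qquad\text{where } e_t=(\cos t,\sin t).
\]
Write $q=|q|e_\theta$, taking the branch of $\theta$ close to $t$, and put
$\rho=s|q|$. For $g=g_0$ the map $(y,t,s)\mapsto(y,\theta,\rho)$ is the
identity on $\{0\}\times J\times\{0\}$ and has Jacobian 1 there. So it embeds a
neighbourhood of this segment.

Let $B_i$ be the disc $|y|<i\varepsilon$. Choosing first $\varepsilon$, then
$s_0$ and then $\N$ small enough, we obtain the following properties for all
$g\in\N$.
\begin{itemize}
\item[(a)] $\Psi_g$ embeds $\overline B_5\times I$ in $\Int Y_b$ and maps
$\overline B_5\times J$ into $\Int Y_{a_0}$.
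\item[(b)] On $\overline B_4\times J\times[-s_0,s_0]$ formula (\ref{rot}) holds
with $(y+sq,t')\in B_5\times I$, the map $(y,t,s)\mapsto(y,\theta,\rho)$ is an
embedding, $|\theta-t|<\delta/2$, and $\chi(t')=0$ for $t$ near the ends of
$J$.
\item[(c)] For $|s|\leq s_0$ the rotation $R_s$ maps
$\Psi_g(\overline B_2\times\supp\chi)$ into $\Psi_g(B_3\times\Int J)$.
\end{itemize}
We regard $B_5$ as a subset of the torus ${\mathbb T}^2=\R^2/2\pi{\mathbb Z}^2$
and fix cutoffs with values in $[0,1]$. The function $\zeta_0(y)$ equals 1 on
$B_1$ and is supported in $B_2$. The function $\zeta_1(y)$ equals 1 on $B_3$
and is supported in $B_4$. The function $c(s)$ on the circle equals 1 near $0$
and is supported in $|s|<s_0$.

Functions with compact support in the open tube are extended to $Y$ by zero.
Any such function satisfies
\begin{equation}\label{aver}
w\equiv\chi(t)\,\overline w(y),\qquad \overline w(y)=\int_Iw\,dt ,
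\end{equation}
because $w-\chi\overline w$ has a compactly supported primitive in $t$.

\begin{lemma}\label{L3}
Let $p$ be a fixed function supported in $\Psi_{g_0}(B_1\times\Int I)$. For $g$
near $g_0$ there are operators $f_g\in\T(1,0)$ and $K_g\in\T(1,2)$ such that
\begin{equation}\label{param}
f_gw\equiv pw+K_gw\qquad\text{for all } w\in C^\infty(Y).
\end{equation}
Here $f_gw$ is a function on $S^2$ supported in $D_a$, and $K_gw$ is supported
in $Y_a$.
\end{lemma}

\begin{proof}
For $h\in C^\infty({\mathbb T}^2)$ put $\hat h=\chi(t)\zeta_0(y)h(y)$ and
\begin{equation}\label{ansatz}
f=\frac12\int_0^{2\pi}\hat h\circ R_s\,ds .
\end{equation}
This is a function on $S^2$ supported in $D_{a_0}$. Denoting
$\tilde c(s)=\frac12(1-c(s)-c(s-\pi))$, we have
\begin{gather*}
f=\tfrac12(f_1+\sigma^*f_1)+f_2\equiv f_1+f_2,\\
f_1=\int c(s)\,\hat h\circ R_s\,ds,\qquad
f_2=\int\tilde c(s)\,\hat h\circ R_s\,ds .
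\end{gather*}

{\it The term $f_2$.} Let $\psi(\tau)$ have integral 1 and be supported in
$|\tau|<(a-a_0)/2$. Since
$f_2\circ\varphi_\tau-f_2=X_g\int_0^\tau f_2\circ\varphi_t\,dt$, we get
$f_2\equiv S_gh$, where
\[
S_gh(\xi)=\iint\psi(\tau)\tilde c(s)\,\hat h(R_s\varphi_\tau\xi)\,ds\,d\tau
\]
is supported in $Y_a$. Consider the map $(s,\tau)\mapsto R_s\varphi_\tau\xi$.
Its $s$-derivative is a non-zero vertical vector. The projections to $S^2$ of
its $\tau$-derivative and of $X_g$ make the angle $s$, and $\sin s\neq0$ on
$\supp\tilde c$. So these three vectors are independent. The kernel of $dy$ is
spanned by $X_g$, and thus
\[
(\xi,s,\tau)\mapsto\left(\xi,\ y(R_s\varphi_\tau\xi)\right)
\]
is a local diffeomorphism near the support of the integrand. Cover this compact
set, taken for $g=g_0$ and $h=1$, by finitely many balls on which the map is an
embedding for all $g$ near $g_0$. A fixed partition of unity and a change of
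variables in each ball give $S_gh(\xi)=\int k_g(\xi,y)h(y)\,dy$, where the
kernel $k_g$ is smooth and is a smooth tame function of $g$. In particular,
$S_g\in\T(0,2)$.

{\it The term $f_1$.} By (c) it is supported in $\Psi_g(B_3\times\Int J)$, so
$f_1\equiv\chi\overline{f_1}$. Using (\ref{rot}) and (b) we find
$\overline{f_1}=N_g(\zeta_0h)$, where
\begin{gather}
N_gh(y)=\iint A_g(y,\rho,\theta)\,h(y+\rho e_\theta)\,d\rho\,d\theta,
\label{N}\\
A_g=\zeta_1(y)\,c(s)\,\chi(t')
\left|\frac{\partial(t,s)}{\partial(\theta,\rho)}\right| .\notag
\end{gather}
The amplitude $A_g$, extended by zero, is smooth and non-negative on
${\mathbb T}^2\times\R^2$, and its support lies in a fixed compact set. By
Appendix A.2, $N_g\in\T(0,1)$, $[N_g,\zeta_0]\in\T(0,2)$, and $N_g$ is a
pseudodifferential operator of order $-1$ with principal symbol
\begin{equation}\label{symbol}
\frac{2\pi}{|\eta|}\sum_{\theta:\ e_\theta\perp\eta}A_g(y,0,\theta).
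\end{equation}
By (b) and the choice of $\chi$, we have $A_g(y,0,\theta)>0$ whenever
$\zeta_1(y)>0$ and $|\theta|\leq\pi/2$. Every $\eta$ is orthogonal to some
$e_\theta$ with $|\theta|\leq\pi/2$. Hence {\it the symbol (\ref{symbol}) is
positive wherever $\zeta_1>0$}. This is the place where the arc has to be
longer than the distance between conjugate points.

{\it The choice of $h$.} Consider on ${\mathbb T}^2$ the operator
\begin{equation}\label{L}
L_g=N_g+(1-\zeta_1)(1-\Delta)^{-1/2}+E ,
\end{equation}
where $E$ has finite rank and a smooth kernel. The principal symbol of $L_g$ is
positive, so $L_g:H^0\to H^1$ is a Fredholm operator of index zero with smooth
kernel and cokernel. We fix $E$, independent of $g$, so that $L_{g_0}$ is
invertible. Then $L_g$ is invertible for $g$ near $g_0$ and
$L_g^{-1}\in\T(1,0)$, see Appendix A.3.

For $g$ near $g_0$ the function $d=\overline{pw}$ is supported in $B_1$. Put
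$h=L_g^{-1}d$ and define $f_gw$ by (\ref{ansatz}). Multiplying the equation
$L_gh=d$ by $\zeta_0$ and using $\zeta_0(1-\zeta_1)=0$, we obtain
\[
N_g(\zeta_0h)=d+[N_g,\zeta_0]h-\zeta_0Eh .
\]
Since $\chi d\equiv pw$ by (\ref{aver}), relation (\ref{param}) holds with
\[
K_gw=\chi(t)\left([N_g,\zeta_0]h-\zeta_0Eh\right)+S_gh .
\]
This function is supported in $Y_a$. The map $w\mapsto h$ is of class
$\T(1,0)$, and the map $h\mapsto K_gw$ is of class $\T(0,2)$.
\end{proof}

\subsection{Removal of the remainder}

Cover $Y_a$ by finitely many sets of the form $\Psi_{g_0}(B_1\times\Int I)$,
and choose functions supported in them whose sum $p$ equals 1 on $Y_a$. Adding
the corresponding relations (\ref{param}), we obtain (\ref{param}) for this
$p$. We keep the notation $f_g$ and $K_g$ for the sums.

The operator $1+K_g$ may have a kernel, which we remove using Lemma \ref{L2}.
Let $b_1,b_2,\dots$ be an orthonormal basis of $H^1(Y)$ formed by smooth
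functions, and let $\ell_i(w)$ be the coordinates of $w$. The operator
$K_{g_0}$ is compact on $H^1$. So for some finite $m$ the operator
\[
K_{g_0}-\sum_{i\leq m}\ell_i(\cdot)\,w_i,\qquad w_i=K_{g_0}b_i ,
\]
has norm less than 1 on $H^1$. The functions $w_i$ are smooth and supported in
$Y_a$. By Lemma \ref{L2} their even parts are $X_{g_0}F_i+f_i$, with $F_i$ odd
and supported in $Y_a$, and $f_i$ supported in $D_a$. For the metric $g$ this
gives $f_i\equiv w_i+(X_g-X_{g_0})F_i$. Therefore
\begin{equation}\label{param2}
f'_gw\equiv pw+K'_gw ,
\end{equation}
where
\begin{gather*}
f'_gw=f_gw-\sum_{i\leq m}\ell_i(w)f_i,\\
K'_gw=K_gw-\sum_{i\leq m}\ell_i(w)\left(w_i+(X_g-X_{g_0})F_i\right).
\end{gather*}
The family $K'_g$ is again of class $\T(1,2)$, and its values are supported in
$Y_a$. Now $1+K'_{g_0}$ is invertible on $H^1$.

We claim that for $g$ near $g_0$
\begin{equation}\label{lower}
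\|w\|_1\leq C\|(1+K'_g)w\|_1 .
\end{equation}
Otherwise there are $g_n\to g_0$ and unit vectors $w^{(n)}\in H^1$ with
$(1+K'_{g_n})w^{(n)}\to0$. The sequence $K'_{g_n}w^{(n)}$ is bounded in $H^2$,
so a subsequence of $w^{(n)}$ converges in $H^1$ to a unit vector $w$. The
operators $K'_{g_n}$ are uniformly bounded and converge to $K'_{g_0}$ on smooth
functions, hence strongly on $H^1$. Thus $(1+K'_{g_0})w=0$, which is
impossible.

By (\ref{lower}) and the Fredholm alternative, $1+K'_g$ is invertible on $H^1$.
Let $w'=(1+K'_g)^{-1}w$. The identity $w'=w-K'_gw'$ shows that $w'$ is smooth
when $w$ is, and that
\[
\|w'\|_{n+2}\leq\|w\|_{n+2}
+C_n\left(\|w'\|_{n+1}+|g|_{n+k}\|w'\|_1\right),\qquad n\geq0 .
\]
By induction and (\ref{lower}), the inverse satisfies (\ref{class}) with
$l=m=1$. It is continuous in $g$ by the resolvent identity, and so it is smooth
tame by (H1).

Finally, let $w$ be supported in $Y_a$, which we may assume by Lemma \ref{L1}.
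Then $w'=w-K'_gw'$ is supported in $Y_a$ as well, so $pw'=w'$. Relation
(\ref{param2}) gives
\[
f'_gw'\equiv(1+K'_g)w'=w .
\]
This completes the proof of Proposition \ref{prop}.

\section{Non-rigidity results}

\subsection{Perturbations supported in the cap}

We now pass to an arbitrary compact surface $M$, orientable or not, with or
without boundary. Let the disc $D_b$ be smoothly embedded in its interior. The
objects supported in $D_b$ or $Y_b$ are transferred from $S^2$ to $M$ by this
embedding.

\begin{theorem}\label{T1}
Let $\pi/2<a<b<\pi$. There are an integer $k$ and a number $\varepsilon_0>0$,
depending only on $a$ and $b$, with the following property. Let $g$ be a metric
on $M$ such that
\begin{equation}\label{close}
|g-g_0|_{C^k(D_b)}<\varepsilon_0 .
\end{equation}
Then for all $(\beta,v)$ in a neighbourhood of zero in
${\cal B}\times{\cal V}$ there are a function $u$ supported in $D_a$ and a
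diffeomorphism $\Phi$ of the bundle of directions of $M$ such that
\[
\Phi^*\left(e^{u+v}\alpha_g\right)=\alpha_g+\beta .
\]
The diffeomorphism $\Phi$ commutes with $\sigma$, is isotopic to the identity,
and equals the identity outside $Y_b$. The pair $(\Phi,u)$ depends smoothly on
$(\beta,v)$ and equals $({\rm id},0)$ at $(0,0)$.
\end{theorem}

\begin{proof}
There is a linear extension operator from $D_b$ to $S^2$ which is bounded in
all $C^n$ norms \cite{Seeley}. Apply it to $g-g_0$. For suitable $k$ and
$\varepsilon_0$ this extends $g|_{D_b}$ to a metric on $S^2$ belonging to $\N$.

Consider the map (\ref{P}) for this metric. For small $(Z,u,v)$ the metric $g'$
stays in $\N$. By section 3 and Proposition \ref{prop}, $DP$ has a smooth tame
family of right inverses. So (H2) gives the required $(Z,u)$ on $S^2$. They are
supported over $D_b$, hence vanish to infinite order over its boundary, and
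extend smoothly by zero over $M$. The isotopy is $\exp(tZ)$, $0\leq t\leq1$.
\end{proof}

The Hilbert form of a reversible Finsler metric is an odd contact form whose
Reeb flow is the geodesic flow. So the case $v=0$ says that {\it a reversible
Finsler metric which is sufficiently close to $g$ and equals $g$ outside the
cap has the same geodesic flow, up to a smooth conjugacy, as a Riemannian
metric $e^{2u}g$}.

For rigidity questions we need the case $\beta=0$. It produces the family
\begin{equation}\label{family}
g^v=e^{2(u(v)+v)}g ,
\end{equation}
where $v$ ranges over a neighbourhood of zero in the infinite dimensional space
${\cal V}$. On the annulus $a\leq r\leq b$ we have $g^v=e^{2v}g$, so different
$v$ give different metrics.

\subsection{Closed surfaces}

Let ${\cal U}$ be the set of metrics on $M$ which satisfy (\ref{close}) for
some embedding of $D_b$.

\begin{theorem}\label{T2}
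Let $M$ be a closed surface. The set ${\cal U}$ is open in the $C^k$ topology,
and any metric on $M$ can be brought into ${\cal U}$ by a conformal change
inside any prescribed disc. For every $g\in{\cal U}$ the family (\ref{family})
has the following properties.
\begin{itemize}
\item[(i)] The geodesic flow of each $g^v$ is smoothly conjugate to that of
$g$. The conjugacy gives a bijection between closed geodesics which preserves
lengths and free homotopy classes.
\item[(ii)] Every neighbourhood of $v=0$ yields uncountably many pairwise
non-isometric metrics.
\item[(iii)] If the Euler characteristic of $M$ is negative, each isometry
class contains only finitely many of the metrics $g^v$. If in addition $g$ has
no non-trivial isometries, the metrics $g^v$ with small $v$ are pairwise
non-isometric.
\end{itemize}
\end{theorem}

\begin{proof}
Openness is clear. By isothermal coordinates and stereographic projection, any
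disc contains a smaller one which is conformally equivalent to a neighbourhood
of the round cap $D_b$. Cutting off the logarithm of the conformal factor
outside $D_b$, we get a metric in ${\cal U}$. Property (i) follows from Theorem
\ref{T1}.

Any neighbourhood of zero in ${\cal V}$ contains a ball $|v|_n<\varepsilon$
with $n\geq1$. Take
\[
v=\nu^{-n-1}\vartheta(x)\cos(\nu x_1),
\]
where $\vartheta\neq0$ is supported in a coordinate disc inside the annulus.
For large $\nu$ this function lies in the ball. On the annulus the curvature of
$g^v$ is $\kappa=e^{-2v}(\kappa_g-\Delta_gv)$. As $\nu\to\infty$, the
derivatives of $v$ up to order $n+1$ stay bounded, while the maximum of
$|\partial_1^n\Delta_gv|$ grows like $\nu$. So the isometry invariant
$\max_M|\nabla^n\kappa|$ of $g^v$ tends to infinity. This invariant is
continuous along the path $g^{tv}$, $0\leq t\leq1$, and for large $\nu$ it
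takes a whole interval of values there. This proves (ii).

An isometry between $g^v$ and $g^{v'}$ is a conformal transformation of
$(M,g)$. If the Euler characteristic is negative, these transformations are the
isometries of the hyperbolic metric conformal to $g$, and they form a finite
group. This gives the first part of (iii). If no non-trivial element $\gamma$
of this group preserves $g$, then $\gamma^*g^v\neq g^{v'}$ for all such
$\gamma$ and all small $v,v'$, which gives the second part.
\end{proof}

Thus {\it on no closed surface is conjugacy rigidity or length spectrum
rigidity a dense property of metrics}, and the same is true within every
conformal class.

The linearized statement holds on the same open set. Apply Proposition
\ref{prop} to $w=v\in{\cal V}$. The function $v-f=X_gF$ integrates to zero over
every closed geodesic, and it equals $v$ on the annulus. Hence for all
$g\in{\cal U}$ the X-ray transform over closed geodesics has an infinite
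dimensional kernel in $C^\infty(M)$.

\subsection{Surfaces with boundary}

\begin{theorem}\label{T3}
Let $M$ be a compact surface with non-empty boundary. Any metric on $M$ can be
brought into the open set ${\cal U}$ by a conformal change in an interior disc.
For every $g\in{\cal U}$ the metrics $g^v$ have the same lens data as $g$, and
no two of them are related by an isometry fixing the boundary pointwise.
\end{theorem}

\begin{proof}
The first statement is proved as before. The conjugacy $\Phi$ preserves time
and is the identity near the boundary, so the exit vectors and travel times
coincide. An isometry between $g^v$ and $g^{v'}$ is a conformal transformation
of $(M,g)$. If it fixes the boundary pointwise, it is the identity by unique
continuation, and then $v=v'$.
\end{proof}

In particular, lens rigidity fails on an open set of metrics with strictly
convex boundary, already on the disc.

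\section{Discussion}

We have shown that non-rigidity of geodesic flows is a stable phenomenon on
surfaces of every topological type. On an orientable closed surface of genus at
least two the negatively curved metrics form an open set and are conjugacy
rigid \cite{Croke}, \cite{Otal}. Together with Theorem \ref{T2} this means that
on such a surface neither rigidity nor its failure is generic.

The size of the cap cannot be reduced. For $b\leq\pi/2$ there are simple
metrics $g$ on $D_b$ arbitrarily close to $g_0$, namely pullbacks of round caps
smaller than a hemisphere. Suppose that $u$ is small and supported in $D_b$,
and that the flows of $g$ and $e^{2u}g$ are conjugate by a map equal to the
identity outside the cap. Then the two simple metrics have the same boundary
distances, and $u=0$ by \cite{Mukh}.

It is easy to preserve only the {\it shortest} length in each homotopy class,
by changing the metric in a region which minimizing geodesics avoid. Our
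deformations preserve the lengths of all closed geodesics, including those
which cross the cap or stay inside it. The families of \cite{CK} have this
property too, but they pass through special metrics. The families
(\ref{family}) pass through every metric of an open set, and so through metrics
having any prescribed generic property.

Several ingredients of the proof come from earlier work. The combination of the
Funk transform with the Nash--Moser theorem is due to Guillemin
\cite{Guillemin}. Tame inversion of perturbed Funk transforms through an
elliptic normal operator was developed in \cite{AMN}. In these papers one
integrates over a smooth family of closed curves or hypersurfaces. The
Nash--Moser theorem has also been applied recently to the dynamics of geodesic
flows on nearly round spheres \cite{rich}. The cancellation of singularities at
conjugate points in the two dimensional X-ray transform was established in
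\cite{MSU}, and it is the mechanism behind section 4.3. It produces functions
whose transform is smoother than expected, whereas we need an exact kernel and
an exact solution of the nonlinear equation. The argument for (\ref{lower}) is
the standard one for collectively compact operators \cite{Ans}.

Our contribution is Proposition \ref{prop}. It solves the transport equation
exactly for all metrics near the round one, and the solution vanishes outside
the cap. Because of this last property the complement of the cap can be
replaced by a surface of any genus with any metric.

Some questions remain. The set ${\cal U}$ contains real analytic metrics, but
the deformations (\ref{family}) are only smooth. The constants in
(\ref{close}) are not explicit, since (\ref{lower}) was obtained by
compactness. Finally, we do not know whether a nearly round cap can be replaced
by any region in which all geodesics have conjugate points.

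\appendix
\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{equation}{0}
\section{Tame estimates}

\subsection{Elementary operators}

The field $X_g$ and the rotations $R_s$ are smooth pointwise functions of the
1-jet of $g$. The objects $\varphi_t$, $\tau$, $\Psi_g^{\pm1}$, $q$, $t'$,
$A_g$ and $k_g$ are obtained from them on fixed compact sets by the following
operations: solving ordinary differential equations for a bounded time,
composing maps, inverting maps with non-degenerate differential,
differentiating, and integrating in a parameter. The division by $s$ in
(\ref{rot}) reduces to the last two operations by Taylor's formula. All these
operations are smooth tame (\cite{Ham}, II.2 and II.3). In particular, on a
small $\N$ the $C^n$ norm of each of these objects is at most $C_n|g|_{n+k}$,
with $k$ independent of $n$.

Since $|g|_k$ is bounded, interpolation gives for $1\leq i\leq n$
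\begin{equation}\label{interp}
\begin{split}
|g|_{i+k}\|h\|_{l+n-i}
&\leq C\left(|g|_{n+k}\|h\|_l\right)^{i/n}\|h\|_{l+n}^{1-i/n}\\
&\leq\epsilon\|h\|_{l+n}+C_\epsilon|g|_{n+k}\|h\|_l ,
\end{split}
\end{equation}
where $\epsilon>0$ is arbitrary.

Let $T_gh$ be the product of a compactly supported coefficient and the
composition of $h$ with a submersion, both of the kind just described. By the
chain rule and interpolation,
\[
\|T_gh\|_n\leq C_n\sum_{i\leq n}|g|_{i+k}\|h\|_{n-i}.
\]
Together with (\ref{interp}) this gives $T_g\in\T(l,l)$, after increasing $k$
by $l$. Integration in a parameter over a bounded interval preserves this
estimate.

\subsection{The operators $N_g$}

Let $A(y,\rho,\theta)$ be smooth and supported in a fixed compact subset of
${\mathbb T}^2\times\R^2$. Denote by $N[A]$ the operator (\ref{N}) with this
amplitude. We claim that
\begin{equation}\label{basic}
\|N[A]h\|_1\leq C|A|_6\|h\|_0,\qquad
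\|N[\rho A]h\|_2\leq C|A|_7\|h\|_0 .
\end{equation}

Expand $A=\sum_{m\in{\mathbb Z}^2}e^{im\cdot y}A_m(\rho,\theta)$. Then $N[A_m]$
is the Fourier multiplier
\[
n_m(\eta)=\iint A_m\,e^{i\rho\,e_\theta\cdot\eta}\,d\rho\,d\theta .
\]
The range of $\theta$ is bounded, so two integrations by parts in $\rho$ give
\[
|n_m(\eta)|\leq C|A_m|_2\int\frac{d\theta}{1+(e_\theta\cdot\eta)^2}
\leq\frac{C|A_m|_2}{1+|\eta|}.
\]
Multiplication by $e^{im\cdot y}$ has norm at most $C(1+|m|)$ on $H^1$, and
$|A_m|_2\leq C(1+|m|)^{-4}|A|_6$. Summation over $m$ proves the first
inequality in (\ref{basic}).

For the second one we use the identity
\[
\rho\,(\nabla h)(y+\rho e_\theta)=
\left(e_\theta\,\rho\,\partial_\rho+e_{\theta+\pi/2}\,\partial_\theta\right)
h(y+\rho e_\theta).
\]
Integration by parts gives
\[
\nabla N[\rho A]=N\left[\rho\nabla_yA-\partial_\rho(\rho e_\theta A)
-\partial_\theta(e_{\theta+\pi/2}A)\right],
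\]
and the first inequality applies.

Since
\begin{equation}\label{leib}
\partial_y\,N[A]h=N[\partial_yA]h+N[A]\partial_yh ,
\end{equation}
estimates (\ref{basic}) and (\ref{interp}) show that $N_g\in\T(0,1)$. The
commutator $[N_g,\zeta_0]$ has the amplitude
\[
A_g\left(\zeta_0(y+\rho e_\theta)-\zeta_0(y)\right)
=\rho A_g\int_0^1e_\theta\cdot\nabla\zeta_0(y+\mu\rho e_\theta)\,d\mu ,
\]
and so it belongs to $\T(0,2)$.

The full symbol of $N[A]$ is
$\iint A\,e^{i\rho\,e_\theta\cdot\eta}d\rho\,d\theta$. The critical points of
the phase are given by $\rho=0$ and $e_\theta\perp\eta$. At each of them the
Hessian has determinant $-|\eta|^2$ and signature zero. By the stationary phase
formula the symbol is classical of order $-1$, with leading term
(\ref{symbol}).

\subsection{Inversion of $L_g$}

By (\ref{basic}), the norm of $L_g-L_{g_0}:H^0\to H^1$ is at most
$C|A_g-A_{g_0}|_6$. So on a small $\N$ the operators (\ref{L}) are invertible,
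with uniformly bounded inverses $H^1\to H^0$. They are elliptic, and hence
$h=L_g^{-1}d$ is smooth when $d$ is.

Differentiate the equation $L_gh=d$ up to $n$ times. By (\ref{leib}) and
(\ref{basic}), an $i$-fold commutator of $L_g$ with coordinate derivatives has
norm at most $C_i|g|_{i+k}$ from $H^0$ to $H^1$. Therefore
\[
\|h\|_n\leq C_n\Big(\|d\|_{n+1}+\sum_{i=1}^n|g|_{i+k}\|h\|_{n-i}\Big).
\]
Using (\ref{interp}) with a small $\epsilon$, and the bound
$\|h\|_0\leq C\|d\|_1$, we obtain
\[
\|h\|_n\leq C_n\left(\|d\|_{n+1}+|g|_{n+k}\|d\|_1\right).
\]
The identity $L_g^{-1}-L_{g'}^{-1}=L_g^{-1}(L_{g'}-L_g)L_{g'}^{-1}$ shows that
the inverse is continuous in $g$. By (H1) it is smooth tame, and thus
$L_g^{-1}\in\T(1,0)$.

\end{document}
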